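\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathpazo}
\usepackage[title]{appendix}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\title{\Large Trace forms, a sharp trilinear inequality, and the spectral determination of generic potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that on every closed connected Riemannian manifold of dimension at least two, the eigenvalues of $\Delta+V$ determine a generic smooth potential $V$ up to isometry. Nothing is assumed about the metric, and the competing potential is an arbitrary smooth function, which may live on a second manifold. The proof rests on the quadratic and cubic Taylor terms of spectral traces under high-frequency perturbations. A sharp trilinear inequality shows that these terms recognise certain radial perturbations, which then serve to read off the potential pointwise.
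\end{abstract}

\section{Introduction}
\subsection{Isospectral Potentials}
Schr\"odinger operators $\Delta+V$ on a closed Riemannian manifold give rise to one of the basic inverse spectral problems: do the eigenvalues determine the potential?\footnote{2020 \emph{Mathematics Subject Classification}: 58J53; 35P20, 35R30, 47A55. \emph{Key words and phrases}: isospectral potentials, trace formulas.} See~\cite{Zel} for a survey. Composing $V$ with an isometry does not change the spectrum. On the circle there is far more freedom, since a typical isospectral set is an infinite-dimensional torus~\cite{MT}. In higher dimensions, non-congruent isospectral potentials arise from separation of variables~\cite{GKa}, from Sunada's method~\cite{Bro} and from torus actions~\cite{GS}. All of these potentials are special. This leaves the question whether, in dimension at least two, a \emph{generic} potential is determined by its spectrum up to isometry.

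The known positive results rely on a particular geodesic flow. Guillemin--Kazhdan~\cite{GK} and Croke--Sharafutdinov~\cite{CS} proved that every potential is determined if the curvature is negative and the length spectrum is simple. On flat tori with a non-degenerate lattice, Eskin--Ralston--Trubowitz~\cite{ERT} obtained rigidity results for large classes of real-analytic potentials. On the round two-sphere there are partial results based on band invariants~\cite{Gui}. On an arbitrary manifold, the heat trace gives regularity of isospectral potentials~\cite{Smi} and, up to dimension three, compactness of isospectral sets~\cite{Bru,Don}. We know of no generic uniqueness theorem in that generality. Related results in other settings include Wolpert's theorem on generic hyperbolic surfaces~\cite{Wol} and the recent work of Wei~\cite{Wei} on analytic planar wells with a reflection symmetry, which uses a semiclassical family of spectra.

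In this paper we answer the question affirmatively for every closed connected manifold of dimension at least two.

\subsection{Summary of Main Results}
Throughout, $(M,g)$ and $(M',g')$ are closed connected smooth Riemannian manifolds, $d=\dim M\geq2$, and $\Delta\geq0$ is the Laplacian. The space $C^\infty(M)$ consists of real functions and has its usual Fr\'echet topology.

\begin{defn}
Potentials $V\in C^\infty(M)$ and $W\in C^\infty(M')$ are isospectral if $\Delta_g+V$ and $\Delta_{g'}+W$ have the same eigenvalues with the same multiplicities.
\end{defn}

\begin{thm}\label{T:Main}
There is a residual set $\G\subseteq C^\infty(M)$ with the following property. If $V\in\G$ is isospectral to $W\in C^\infty(M')$, then $V=W\circ\varphi$ for an isometry $\varphi:M\to M'$.
\end{thm}

Taking $M'=M$ gives the answer to the question above.

\begin{cor}
For generic $V\in C^\infty(M)$, the smooth potentials on $M$ isospectral to $V$ form a single orbit of the isometry group. In particular this set is compact, and it equals $\{V\}$ if the isometry group is trivial.
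\end{cor}

This covers round spheres, all flat tori, and hyperbolic manifolds regardless of the multiplicities in their length spectrum.

\begin{rem}
The theorem is false for $d=1$ by~\cite{MT}. Genericity is meant in the sense of Baire, and $\G$ may depend on $M'$. One can of course treat countably many $M'$ at once.
\end{rem}

Most of the work goes into the following pointwise statement.

\begin{thm}\label{T:Jets}
There is a residual set $\G_0\subseteq C^\infty(M)$ with the following property. If $V\in\G_0$ is isospectral to $W\in C^\infty(M')$, then for every $x\in M$ there is $x'\in M'$ such that $W(x')=V(x)$ and the Hessians $\nabla^2W(x')$ and $\nabla^2V(x)$ have the same eigenvalues.
\end{thm}

Here is the idea. A category argument shows that a dense set of small perturbations of $V$ have isospectral partners near $W$. We perturb $V$ at a high frequency $1/h$. The quadratic Taylor term of $\Tr f(h^2(\Delta+V))$ shows that the partner is perturbed in the same frequency bands. Test functions that live in the gaps between these bands then give inequalities for the cubic term, which is an integral over triangles of frequencies. We design a radial perturbation that is extremal for these inequalities, so that the partner has to contain a copy of it. The terms of relative order $h^2$ force the two potentials to agree at the two centres. A cluster of such perturbations gives the Hessian.

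Several ingredients have precedents. Simplex formulas for the Taylor terms of the heat trace appear in~\cite{CdV,BS,BGVZ}, and the circumscribed circle of the momentum triangle appears in the evaluation of fermion loops~\cite{NM}. Positivity of the quadratic term underlies~\cite{Bru,Don,SZ,Smi}. Combining Cauchy--Schwarz with a conditionally negative kernel on the sphere is an idea of Foschi~\cite{Fos}. The passage from local invariants to an isometry is in the spirit of Cartan's equivalence method.

Section~\ref{S:Forms} introduces the trace forms, and Section~\ref{S:Pert} applies them to isospectral pairs. Section~\ref{S:Ineq} proves the trilinear inequality. Theorem~\ref{T:Jets} is proved in Section~\ref{S:Jets} and Theorem~\ref{T:Main} in Section~\ref{S:Main}. Appendix~\ref{A:Symbols} contains the symbol computations. By Weyl's law we may assume that $M$ and $M'$ have the same dimension and volume.

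\numberwithin{thm}{section}
\section{Multilinear Trace Forms}\label{S:Forms}
This section applies to either manifold. We let $h\to0$, passing to subsequences when convenient, and put
\[
L=h^2\Delta,\qquad \langle u,v\rangle=(2\pi h)^{-d}\int uv,\qquad \|u\|^2=\langle u,u\rangle .
\]
On $\R^d$ we take $h=1$ and write $u(z)=\int\hat u(\xi)e^{iz\cdot\xi}d\xi$, so that $\|u\|^2=\int|\hat u|^2$. \emph{Negligible} means $O(h^\infty)$, in every $C^j$ norm in the case of functions. We use the semiclassical symbolic and functional calculus as in~\cite{DS}.

A function $u$ has \emph{spectrum in} $I$ if $u=1_I(L)u$. A family is \emph{band-limited} if this holds for a fixed compact $I$, and then Bernstein's inequality gives $\|h^j\nabla^ju\|_\infty\lesssim\|u\|$. A \emph{limit at} $x_h$ is a limit in the coordinates $z\mapsto\exp_{x_h}(hz)$. Bounded band-limited families have subsequential limits in $C^\infty_{\rm loc}(\R^d)$, and $\psi(L)$ becomes the multiplier $\psi(|\xi|^2)$ in the limit.

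\subsection{Definition and Symbols}
\begin{defn}
A background is a family of potentials $U=U_h$ such that, for some $\theta\in[0,1)$ and all $j$, we have $\|U\|_{C^j}\leq C_jh^{-\theta\max(j-2,0)}$. We write $L_U=L+h^2U$.
\end{defn}

Let $F\in C_c^\infty(0,\infty)$ be real. Write $F(E)=\int_{\Re\tau=1}e^{-\tau E}\,dm_F(\tau)$, where $m_F$ has a Schwartz density, and set
\begin{align*}
\check F(E)&=\int(\tau/\pi)^{d/2}e^{-\tau E}\,dm_F(\tau),\\
T^U_{n,F}(u_1,\dots,u_n)&=\int(\tau/\pi)^{d/2}(-\tau)^n\int_{\Sigma_n}\Tr\big(u_1e^{-s_1\tau L_U}\cdots u_ne^{-s_n\tau L_U}\big)\,ds\,dm_F(\tau).
\end{align*}
Here $\Sigma_n=\{s_i\geq0,\ \sum s_i=1\}$ and $ds=ds_1\cdots ds_{n-1}$. If all arguments are equal we write only one. The forms are cyclic, and they are symmetric for $n\leq3$ because the heat kernel is. For $\|u\|_\infty\leq1$, Duhamel's formula and H\"older's inequality for Schatten norms give
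\begin{equation}\label{eq:Taylor}
\Tr\check F(L_U+u)=\Tr\check F(L_U)+\sum_{n=1}^N\frac1nT^U_{n,F}(u)+O\big(h^{-d}\|u\|_\infty^{N+1}\big).
\end{equation}
This is an instance of the Taylor expansion of a trace in multiple operator integrals, cf.~\cite{ST,HMN}. All error terms below are controlled by finitely many derivatives of $F$, for $F$ supported in a fixed compact set.

\begin{lem}\label{L:Bound}
For $n\geq2$ and $i\neq j$,
\[
|T^U_{n,F}(u_1,\dots,u_n)|\lesssim\|u_i\|\|u_j\|\prod_{k\neq i,j}\|u_k\|_\infty .
\]
If the trace is written as an integral over $M^n$, the region where two of the points are more than $\rho h$ apart satisfies this bound with an extra factor $O(\rho^{-\infty})$.
\end{lem}
\begin{proof}
Let $p_z$ be the kernel of $e^{-z(\Delta+U)}$. The complex Gaussian bound~\cite[Theorem~4.1]{CoS}, applied to $\Delta+U+\|U\|_\infty+1$, states that
\[
|p_z(x,y)|\lesssim(\Re z)^{-d/2}\exp\big(-c\dist(x,y)^2\,\Re z^{-1}\big),\qquad 0<\Re z\leq1.
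\]
Let $q_t$ be the heat kernel of $\Delta$. Its Gaussian lower bound gives $|p_{s\tau h^2}|\lesssim|\tau|^dq_{st}$ with $t=C|\tau|^2h^2$. Every marginal of the measure $\prod_kq_{s_kt}(x_k,x_{k+1})\,dx$ has density $q_t(x,x)\lesssim h^{-d}$, so Cauchy--Schwarz proves the first claim. For the second, use half of each Gaussian exponent to extract a factor $e^{-c\rho^2/|\tau|^2}$.
\end{proof}

Given $\xi_1+\dots+\xi_n=0$, let $\zeta_i=\xi_1+\dots+\xi_i$ be the vertices of the corresponding polygon, and put
\[
v(s,\xi)=\sum_{i<j}s_is_j|\zeta_i-\zeta_j|^2,\qquad\lambda(y)=\int_0^1F''(s(1-s)y)\,ds .
\]
The function $\mu(y)=\sqrt y\,\lambda(y)$ is an Abel transform of $F''$:
\begin{equation}\label{eq:Abel}
\mu(y)=\int_\R F''(y/4-t^2)\,dt,\qquad F''(E)=\frac4\pi\int_\R\mu'(4E-4t^2)\,dt.
\end{equation}
In particular, replacing $F$ by $F'$ replaces $\lambda$ by $\mathcal A\lambda:=4\lambda'+2\lambda/y$.

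\begin{lem}\label{L:Symbol}
The trace $\Tr\check F(L_U)$ is negligible. Write $T^U_{n,F}(u_1,\dots,u_n)=\langle u_1,B(u_2,\dots,u_n)\rangle$. On band-limited arguments, $B$ is a multilinear semiclassical pseudodifferential operator. In any chart its symbol has an expansion $\sum_jh^j\sigma_j(x,\xi)$ with the following properties, where lengths are measured by $g(x)$.
\begin{enumerate}
\item We have $\sigma_0=\int_{\Sigma_n}F^{(n)}(v)\,ds$, and $\sigma_j$ is a finite sum of terms
\[
a(x)\,\xi^\alpha\int_{\Sigma_n}s^\gamma F^{(n+k)}(v)\,ds,\qquad k\geq0 .
\]
Here $a$ is a universal polynomial of weight $j$ in $g^{-1}$ and the jets of $g$ and $U$. A derivative has weight one and $U$ has weight two.
\item For $n=2$, $\sigma_j$ is a finite sum of terms $a(x)\xi^\alpha|\xi|^{-2l}\lambda^{(k)}(|\xi|^2)$ with $k\geq0$.
\end{enumerate}
\end{lem}

The proof is in Appendix~\ref{A:Symbols}. Each order of the expansion gains at least $h^{1-\theta}$. The first part and non-stationary phase give the following.

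\begin{cor}\label{C:Support}
Let $u_i$ have polynomially bounded norm and spectrum in a closed set $I_i$, where all but at most one $I_i$ are compact. If $v(s,\xi)<\min\supp F$ for all $s$ and all closed polygons with $|\xi_i|^2\in I_i$, then $T^U_{n,F}(u_1,\dots,u_n)$ is negligible.
\end{cor}

\subsection{The Quadratic and Cubic Forms}
By~\eqref{eq:Abel}, every $\lambda\in C_c^\infty(0,\infty)$ comes from a smooth $F$ that vanishes for $4E\leq\min\supp\lambda$. When working with band-limited functions, we cut this $F$ off well beyond the values of $v$ that can occur. We then write $Q^U_\lambda=T^U_{2,F}$ and $C^U_\lambda=T^U_{3,F}$. By Lemma~\ref{L:Symbol}(2), $Q_\lambda^U$ is negligible if one argument has spectrum away from $\supp\lambda$.

\begin{defn}
A bump is a function $0\leq\chi\in C_c^\infty(0,\infty)$ that is positive exactly on a non-empty interval and satisfies $|\chi^{(k)}|\leq C_{k,\eps}\chi^{1-\eps}$ for all $k$ and all $\eps\in(0,1)$.
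\end{defn}

The estimate is automatic if $\chi$ is monotone near the two endpoints, by the Landau--Kolmogorov inequality on half-lines. It is preserved under multiplication by positive smooth functions.

\begin{lem}\label{L:Weight}
Let $\chi$ be a bump, $\Lambda\in C_c^\infty(0,\infty)$, and $\tilde u=(\chi+h^{10})^{-1/2}(L)u$. For band-limited $u$,
\begin{align*}
Q^U_\chi(u)&\geq\tfrac12\langle\chi(L)u,u\rangle-O(h^\infty)\|u\|^2,\\
Q^U_{\Lambda/(\chi+h^{10})}(u)&=\langle\Lambda(L)\tilde u,\tilde u\rangle+o(\|\tilde u\|^2).
\end{align*}
\end{lem}
\begin{proof}
Put $\chi_N=\chi+h^N$, and let $B_\lambda$ be the operator of $Q^U_\lambda$. Every derivative of $\chi_N^s$ is $O(h^{-\eps}\chi_N^s)$ for all $\eps>0$. By Lemma~\ref{L:Symbol}(2), every term after the first in the symbols of
\[
\chi_N^{-1/2}(L)\,(B_\chi+h^N)\,\chi_N^{-1/2}(L)\quad\text{and}\quad\chi_N^{1/2}(L)\,B_{\Lambda/\chi_N}\,\chi_N^{1/2}(L)
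\]
is therefore $O(h^{1-\theta-\eps})$. All derivatives of the functions involved are bounded by one fixed power of $1/h$, so the remainders are small if we expand far enough. Hence the two operators are $1+o(1)$ and $\Lambda(L)+o(1)$. Take $N$ arbitrarily large in the first and $N=10$ in the second.
\end{proof}

The principal symbol of $C_\lambda^U$ is a smooth function $\kappa_\lambda(y_1,y_2,y_3)$ of the squared sides $y_i=|\xi_i|^2$ of a triangle. Let $S$ be the area and $R$ the circumradius of this triangle, and call $4\max_sv$ its \emph{size}. The size is non-decreasing in each $y_i$. With the circumcentre as origin we have $v=R^2-|\sum s_i\zeta_i|^2$. So the size of an acute triangle is $4R^2$, and it equals $4a^2/(4a-b)$ for squared sides $(a,a,b)$. On acute triangles $R$ is strictly increasing in each side, since $\sum\arcsin(|\xi_i|/2R)=\pi$.

\begin{lem}\label{L:Triangle}
Consider a non-degenerate triangle.
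\begin{enumerate}
\item If it is acute and all $y_i<\min\supp\lambda$, then $\kappa_\lambda=\pi F''(R^2)/(2S)$.
\item If $\lambda$ is a bump supported in $(\max(y_1,y_2),y_3)$, then $\kappa_\lambda<0$.
\end{enumerate}
Moreover, let $J$ be a bounded open interval in $(0,\infty)$. On a compact subinterval of $J$, the function $y\mapsto F''(y/4)$ can be made equal to any smooth function by choosing a suitable bump $\lambda$ supported in $J$.
\end{lem}
\begin{proof}
We have $2S\kappa_\lambda=\int F'''(R^2-|x|^2)\,dx$, the integral being over the triangle. The line through the $i$th side has squared distance $R^2-y_i/4$ from the origin. In the first case the integrand is supported inside the triangle, and polar coordinates give the formula.

In the second case its support misses the lines through the two shorter sides and lies on their inner sides. We may thus integrate over the half-plane bounded by the third side. By~\eqref{eq:Abel}, and since $\mu$ vanishes on $[y_3,\infty)$,
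\[
2S\kappa_\lambda=\int_0^\infty4\mu'(4R^2-4x^2)\,dx=-\int_0^\infty\frac{\mu(4R^2-4x^2)}{2x^2}\,dx<0.
\]

For the last claim, take $F''(y/4)=NG_0(y)+G(y)$. Here $G\in C_c^\infty(J)$ extends the prescribed function, and $G_0$ is a bump supported in $J$ to the left of $\supp G$ and increasing near its left endpoint. For large $N$, the function $\mu$ increases near that endpoint and is positive on the rest of $J$ to its right. Multiply $\mu$ by a decreasing cutoff to the right of $\supp G$. By~\eqref{eq:Abel} this does not change $F''$ further left.
\end{proof}

\subsection{Radial Arguments}
A radial function $\beta$ on $\R^d$ has \emph{profile} $\chi$ if $\hat\beta(\xi)=\chi(|\xi|^2)$. Our profiles are smooth and compactly supported. Let $\beta_x$ be the function $\beta(\dist(x,\cdot)/h)$, multiplied by a fixed cutoff inside the injectivity radius. Up to a negligible error, it has spectrum in any neighbourhood of $\supp\chi$. The same function of the radius, regarded on $\R^{d+2}$, has profile $-\chi'/\pi$. We write
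\[
T^{\R^k}_{n,F}(u_1,\dots,u_n)=\int\sigma_0\prod_i\hat u_i(\xi_i)\,d\xi_2\cdots d\xi_n
\]
for the Euclidean forms. The next lemma is also proved in Appendix~\ref{A:Symbols}.

\begin{lem}\label{L:Radial}
Let $n\in\{2,3\}$ and let $\beta^1,\dots,\beta^n$ be radial. Then
\begin{equation}\label{eq:Radial}
T^U_{n,F}(\beta^1_x,\dots,\beta^n_x)=T^{\R^d}_{n,F}+h^2\Big(U(x)-\frac{\Scal(x)}6\Big)T^{\R^d}_{n,F'}-h^2\,\frac{\pi\Scal(x)}3\,T^{\R^{d+2}}_{n,F}+O(h^4),
\end{equation}
where the forms on the right are evaluated at $(\beta^1,\dots,\beta^n)$. If $\gamma$ is the Euclidean version of $B(\beta^2,\dots,\beta^n)$, then $\|B(\beta^2_x,\dots,\beta^n_x)-\gamma_x\|=O(h^2)$. If the centres are different but $O(h)$ apart, the form equals the corresponding Euclidean form up to $O(h^2)$.

Let now $n=2$, let the profile $\chi$ of $\beta=\beta^1=\beta^2$ be a bump, and take $\lambda=\Lambda/(\chi+h^{10})$. Then~\eqref{eq:Radial} holds with $\lambda=\Lambda/\chi$ on the right. Moreover $\|(\chi+h^{10})^{1/2}(L)(B\beta_x-\gamma_x)\|=O(h^2)$, where $\gamma$ has profile $\Lambda$.
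\end{lem}

\section{High-Frequency Perturbations}\label{S:Pert}
In this section we construct $\G_0$ and show how a perturbation of $V$ is passed on to an isospectral partner.

\begin{lem}\label{L:Baire}
There is a residual set $\G_0\subseteq C^\infty(M)$ with the following property. Let $V\in\G_0$ be isospectral to $W$, and let $O$ be a neighbourhood of $W$. Then the elements of $\G_0$ that are isospectral to an element of $O$ are dense in a neighbourhood of $V$.
\end{lem}
\begin{proof}
Let $(O_k)$ be a countable base of $C^\infty(M')$, and let $A_k$ be the set of potentials isospectral to an element of $O_k$. Let $Z_k$ be the closed set of points all of whose neighbourhoods meet $A_k$ in a non-meagre set. By second countability $A_k\setminus Z_k$ is meagre, and $\partial Z_k$ is nowhere dense. Take for $\G_0$ the complement of $\bigcup_k(A_k\setminus\operatorname{int}Z_k)$.
\end{proof}

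Fix such a pair $V,W$ and $\eta\in(0,1)$. Let $\mathcal B\subset(0,\infty)$ be compact. Let $u=u_h$ satisfy $\|u\|\lesssim1$ and have spectrum in any neighbourhood of $\mathcal B$, up to a negligible error. For large $K\notin\mathbb Z$ and small $h$, the potential $V+h^Ku$ lies in the neighbourhood given by Lemma~\ref{L:Baire}. So there are isospectral potentials $V_h\in\G_0$ and $W_h$ with
\begin{equation}\label{eq:Pair}
\|V_h-V-h^Ku\|_{C^{\lfloor1/h\rfloor}}\leq e^{-1/h},\qquad\|W_h-W\|_{C^{d+3}}<\eta .
\end{equation}
Let $\Upsilon(\omega)$ and $\Upsilon'(\omega)$ be the ordinary $L^2$ norms of $1_{[\omega,\infty)}(\sqrt\Delta)V_h$ and $1_{[\omega,\infty)}(\sqrt\Delta)W_h$.

\begin{prop}\label{P:Transfer}
If $K$ is large enough, then for all $s\geq0$ and $\omega\geq1$,
\begin{equation}\label{eq:Besov}
\Upsilon'(\omega)\leq C_s\,\omega^{-K-d/2}(1+h\omega)^{-s}.
\end{equation}
We can write $W_h=U+h^K(u'+r)$, where $U$ is a background with spectrum in $[0,o(1)]$ and $\|W_h-U\|_{C^3}\to0$, the family $u'$ is band-limited, $\|u'\|\lesssim h^{-1}$ and $\|r\|\lesssim h^{2K}$. Moreover:
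\begin{enumerate}
\item $Q^U_\lambda(u')=Q^V_\lambda(u)+O(h^{K/2})$ if $\lambda$ is supported in a fixed compact subset of $(0,\infty)$ and all its $C^j$ norms are $O(h^{-11})$;
\item $\|1_I(L)u'\|=O(h^{K/4})$ if $I\subset(0,\infty)$ is compact and disjoint from $\mathcal B$;
\item $C^U_\lambda(u')\leq C^V_\lambda(u)+O(h^{K/2})$ if $\lambda$ is a bump with support disjoint from $\mathcal B$.
\end{enumerate}
\end{prop}
\begin{proof}
We first show that for every $N$ there are $c\in(0,1)$ and $C$ such that, for large $\omega$,
\begin{equation}\label{eq:Tail}
\Upsilon'(\omega)^2\leq C_0\Upsilon'(2\omega)^2+C\big(\omega^{-1}\Upsilon'(c\omega)^2+\Upsilon(c\omega)^2+\omega^{-N}\big),
\end{equation}
where $C_0$ depends only on $M'$. Fix $F$ with $\lambda\geq1_{[1,4]}$ on $[0,4]$. Apply~\eqref{eq:Taylor} to high order, with parameter $1/\omega$ and background zero, to $\omega^{-2}V_h$ and $\omega^{-2}W_h$. The two traces are equal. Split each potential at frequency $c\omega$. Both parts are uniformly bounded, by Sobolev embedding.

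For small $c$, terms with at most one high-frequency argument are $O(\omega^{-\infty})$ by Corollary~\ref{C:Support}. We estimate the others by Lemma~\ref{L:Bound} and divide by $\omega^{d-4}$. The terms for $V_h$ are then $O(\Upsilon(c\omega)^2)$, and those for $W_h$ with $n\geq3$ are $O(\omega^{-2}\Upsilon'(c\omega)^2)$. In the remaining quadratic term, split once more at frequency $2\omega$. On the lower part the operator $B$ is $\lambda(\omega^{-2}\Delta)+O(\omega^{-1})$, and on the upper part it is bounded by a fixed constant. This proves~\eqref{eq:Tail}.

Take $4^K>2C_0$. By~\eqref{eq:Pair} there is $A_0\geq1$ with
\[
\Upsilon(\omega)\leq C_N\omega^{-N}+Ch^{K+d/2}1_{\{\omega<A_0/h\}}\quad\text{for all }N.
\]
Multiply~\eqref{eq:Tail} by $\omega^{2K+d}(1+h\omega)^{2s}$ and take the supremum over $\omega$, which is finite because $W_h$ is smooth. Above a fixed frequency the first two terms on the right can be absorbed, and the others are bounded. This gives~\eqref{eq:Besov}.

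Next let $\mathcal S(A)=\sup_{\omega\geq A/h}(h\omega)^K\Upsilon'(\omega)$ and take $N\geq6K+d$. For $cA\geq A_0$, \eqref{eq:Tail} gives $\mathcal S(A)^2\lesssim h\,\mathcal S(cA)^2+h^N$. Finitely many iterations produce an $A$ with $\Upsilon'(A/h)\lesssim h^{3K+d/2}$.

Put $\theta=1-(K+d/2)^{-1}$. Let $U$, $h^Ku'$ and $h^Kr$ be the parts of $W_h$ with frequency below $h^{-\theta}$, between $h^{-\theta}$ and $A/h$, and above $A/h$. The stated bounds, and also $\|r\|_\infty\lesssim1$, follow from these estimates and Bernstein's inequality on dyadic pieces.

Now apply~\eqref{eq:Taylor} with the backgrounds $U$ and $V$. The terms of degree zero and one are negligible. With $\delta=h^{K+2}$, isospectrality gives
\[
\tfrac12Q^U_\lambda(u')+\tfrac\delta3C^U_\lambda(u')=\tfrac12Q^V_\lambda(u)+\tfrac\delta3C^V_\lambda(u)+O(h^{2K-d})
\]
for fixed $\lambda$. The cubic forms are $O(h^{-3})$, and for $\lambda$ as in (1) these bounds lose only a factor $h^{-11}$. This proves (1). If $\lambda$ is a bump supported away from $\mathcal B$, then $Q^V_\lambda(u)$ is negligible. The first inequality of Lemma~\ref{L:Weight} now gives (2) and (3).
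\end{proof}

\section{A Sharp Trilinear Inequality}\label{S:Ineq}
We now design the radial perturbation. This section takes place on $\R^d$, and implied constants do not depend on the small parameter $w$.

\subsection{Three Bands}
The perturbation has three components, labelled $p,b,m$, with bands
\[
I_p=[1-2w,1+2w],\qquad I_b=[1.43,1.46],\qquad I_m=[1.98,y_*],\quad y_*<4.
\]
The profile of the component $\beta^\alpha$ is a bump $\chi_\alpha$ supported in the interior of $I_\alpha$, normalised by $\int\chi_\alpha(|\xi|^2)\,d\xi=1$. We fix $\chi_b$, and take for $\chi_p$ a multiple of a fixed function of $(y-1)/w$. The number $y_*$ and the bump $\chi_m$ will be chosen below, before $w$. We also write $\chi_\alpha$ for $\chi_\alpha(|\xi|^2)$, and put $\chi=\chi_p+\chi_b+\chi_m$.

We use four \emph{types} $t$ of triangles, named after the bands of their sides. Each has a window that avoids the bands:
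\[
J_{ppp}=(1.1,1.4),\quad J_{ppb}=(1.38,1.4),\quad J_{bbb}=(1.8,1.97),\quad J_{ppm}=(1.96,1.97).
\]
For $t=ppb,ppm$, fix a bump $\lambda$ supported in $J_t$ and put $k_t=-\kappa_\lambda$. This is positive on triangles of type $t$ by Lemma~\ref{L:Triangle}. For $t=ppp,bbb$, put $k_t=1/S$. These triangles are acute, with sizes $4/3+O(w)$ and in $[1.90,1.95]$ respectively. By the same lemma, every kernel $G(R^2)k_t$ with $G$ smooth agrees on them with $\kappa_\lambda$ for some bump $\lambda$ supported in $J_t$.

For $t=\alpha_1\alpha_2\alpha_3$, let $\E_t$ be the expectation for the probability measure proportional to
\[
k_t\prod_i\chi_{\alpha_i}(|\xi_i|^2)\,d\xi_1\,d\xi_2,\qquad\xi_1+\xi_2+\xi_3=0 .
\]
The measure $d\xi_1d\xi_2$ pushes forward to a multiple of $S^{d-3}dy_1dy_2dy_3$. Hence the law of $\xi_i$ is $\chi_{\alpha_i}d\xi$ times a smooth radial density, which is bounded above and below on $I_{\alpha_i}$ and has bounded derivative. The law of $(\xi_1,\xi_2)$ has a bounded density with respect to $\chi_{\alpha_1}\otimes\chi_{\alpha_2}$. For $t\in\mathcal T:=\{ppb,bbb,ppm\}$ this density is bounded in $C^1$ uniformly in $w$.

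For $t=ppb$ the density converges uniformly, as $w\to0$, to a function of the angle between $\xi_1$ and $\xi_2$ that is positive on an interval. A fixed power of the associated Markov kernel is therefore bounded below. By Doeblin's argument there is $c>0$ such that
\begin{equation}\label{eq:Gap}
|\E_{ppb}\,\psi_1\psi_2|\leq(1-c)\,\E_{ppb}|\psi_1|^2\quad\text{whenever }\E_{ppb}\,\psi_1=0 .
\end{equation}
Here and below $\psi_i=\psi(\xi_i)$.

We consider functions $f\in L^2(\chi\,d\xi)$ with $f(-\xi)=\overline{f(\xi)}$, and write $\|f\|_\alpha^2=\int|f|^2\chi_\alpha$ and $\|f\|_\chi^2=\int|f|^2\chi$. Put
\[
D_t(f)=\E_t\Big(\frac12\sum_i(|f_i|^2-1)+1-f_1f_2f_3\Big),\qquad H_t(\phi)=\E_t\Big(\frac12\sum_i|\phi_i|^2-\sum_{i<j}\phi_i\phi_j\Big).
\]
These are real, and $D_t(1+\phi)=H_t(\phi)-\E_t\,\phi_1\phi_2\phi_3$.

\begin{prop}\label{P:Sharp}
One can choose $\chi_m$ and constants $A_t>0$ such that, for all small $w$,
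\[
\|f-1\|_\chi^2\leq\sum_{t\in\mathcal T}A_tD_t(f)
\]
whenever $f\geq0$ and $f^2$ has mean one on each sphere centred at the origin.
\end{prop}
\begin{proof}
Put $\phi=f-1$ and $\nu=f^2-1$. Then $\nu$ is even, has zero spherical means, and satisfies $\int|\nu|\chi_\alpha\leq2\|\phi\|_\alpha$. Expanding the square gives
\begin{equation}\label{eq:X}
X_t^2:=\E_t(f_1f_2-f_3)^2=2D_t+\E_t\,\nu_1\nu_2 .
\end{equation}
Let $[\nu]$ be the supremum of $|\int\psi\nu\chi_p|$ over $\|\psi\|_{C^1}\leq1$. Note that $|\E_{ppb}\,\nu_1\nu_2|\lesssim\|\phi\|_p[\nu]$.

\emph{The band $b$.} Put $P^2=\E_{bbb}\,\phi_1^2\leq2$ and $Y=\sup_\xi|\E_{bbb}(\nu_2\mid\xi_1=\xi)|$. The identity
\[
\phi_1(f_2+f_3)=(f_1f_2-f_3)+(f_1f_3-f_2)
\]
and $f\geq0$ give $\E_{bbb}\,\phi_1^2(1+\nu_2)\leq2X_{bbb}^2$. By~\eqref{eq:X} we get $P^2\leq4D_{bbb}+6PY$, and so
\[
P^2\leq8D_{bbb}+36Y^2.
\]
Each conditional expectation in $Y$ can be written as $\E_{ppb}\,\psi_3(f_3^2-1)$ with $\psi$ bounded in $C^1$. Replacing $f_3^2$ by $f_1^2f_2^2$ costs $O(X_{ppb})$. Since $f_1^2f_2^2-1=\nu_1f_2^2+\nu_2$, we obtain $Y\lesssim X_{ppb}+[\nu]$.

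\emph{The band $p$.} Under $\E_{ppb}$, the variance of $f_1$ is $1-(\E f_1)^2\geq1-\E f_1=\frac12\E\phi_1^2$. So~\eqref{eq:Gap} gives
\[
\|\phi\|_p^2\lesssim\E_{ppb}(f_1-f_2)^2=\E_{ppb}(f_1f_2-1)^2-\E_{ppb}\,\nu_1\nu_2\lesssim X_{ppb}^2+\|\phi\|_b^2+\|\phi\|_p[\nu].
\]
Combining these bounds with~\eqref{eq:X}, we find positive constants, independent of $\chi_m$, such that
\begin{equation}\label{eq:pb}
\|\phi\|_p^2+\|\phi\|_b^2\leq AD_{bbb}+A'D_{ppb}+C_1[\nu]^2 .
\end{equation}

\emph{The band $m$.} Let $\gamma$ be the angle between $\xi_1$ and $\xi_2$, and put
\[
Z=\iint e^{\cos^2\gamma}\,\nu_1\nu_2\,\chi_p\otimes\chi_p=\sum_{k\geq0}\frac1{k!}\Big|\int(\xi/|\xi|)^{\otimes2k}\,\nu\chi_p\Big|^2 .
\]
Even polynomials are dense in the even continuous functions on the unit sphere, and the $C^1$ unit ball is precompact in the supremum norm. Hence $C_1[\nu]^2\leq\frac14\|\phi\|_p^2+C_2Z$ for some $C_2$ and all small $w$.

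As $w\to0$, the density of $(\xi_1,\xi_2)$ under $\E_{ppm}$ converges uniformly to a multiple of $k_{ppm}(1,1,y)\chi_m(y)$, where $y=2+2\cos\gamma$. The band $I_m$ contains a neighbourhood of $2$, and $y_*$ may be close to $4$. Given $\eps>0$, we can therefore choose $\chi_m$ so that the even part of this limit, as a function of $\cos\gamma$, is uniformly within $\eps$ of $c_d(e-e^{\cos^2\gamma})$. Here $c_d>0$ is the normalising constant. For small $w$, \eqref{eq:X} now gives
\[
2D_{ppm}\geq X_{ppm}^2+c_dZ-8\eps\|\phi\|_p^2 .
\]
Take $\eps=c_d/(32C_2)$ and insert this in~\eqref{eq:pb}. Finally, use $\|\phi\|_m\lesssim X_{ppm}+\|\phi\|_p$.
\end{proof}

We need the equality case and the second variation of this inequality.

\begin{cor}\label{C:Rigid}
\begin{enumerate}
\item Let $(f^j)$ be a countable family such that $\sum_j|f^j|^2$ has spherical means at most one and $\sum_j\E_tf_1^jf_2^jf_3^j\geq1$ for all four types. Then one $f^j$ equals $e^{iz\cdot\xi}$ for some $z\in\R^d$, and the others vanish.
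\item If $\phi$ has zero spherical means and $\int\xi\,\phi\,\chi_b^2\,d\xi=0$, then $\sum_{t\in\mathcal T}A_tH_t(\phi)\gtrsim\|\phi\|_\chi^2$.
\end{enumerate}
\end{cor}
\begin{proof}
(1) Add a non-negative radial function to $\sum_j|f^j|^2$ to obtain $f^2$ with spherical means one. Then $D_t(f)\leq0$, so $f=1$ and $\sum_jf_1^jf_2^jf_3^j=1$ almost surely for each type. For three vectors in the unit ball of $\ell^2$, this forces all three to be unimodular multiples of the same basis vector. The annulus $\{\chi_b>0\}$ is connected, so the type $bbb$ shows that the index $j$ is constant on it. The types $ppb$ and $ppm$ give the same index on the other two annuli.

Write $f$ for this $f^j$. Integrating $f(\xi_1)=f(\xi_1+\xi_2)\overline{f(\xi_2)}$ against a test function in $\xi_2$ shows that $f$ is smooth on $\{\chi_b>0\}$. Differentiating shows that $\nabla f/f$ is constant there. Since $f(-\xi)=\overline{f(\xi)}$ and $f_1f_2f_3=1$, we get $f=e^{iz\cdot\xi}$ on this annulus. Divide by this character. Then $\E_{ppb}f_1f_2=1$, so by~\eqref{eq:Gap} $f$ is the constant $\pm1$ on $\{\chi_p>0\}$. The type $ppp$ fixes the sign, and the type $ppm$ gives $f=1$ on $\{\chi_m>0\}$.

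(2) The real part of $\phi$ is even and the imaginary part is odd, so they are orthogonal for $H_t$. For bounded real $\phi$, apply Proposition~\ref{P:Sharp} to $1+s\phi$, normalised on each sphere, and let $s\to0$. The general real case follows by density.

For $\phi=i\vartheta$ we have $H_t(\phi)=\frac12\E_t(\vartheta_1+\vartheta_2+\vartheta_3)^2$. The form $H_{bbb}$ is a compact perturbation of a coercive form. Arguing as in (1), its kernel consists of the linear functions, which the moment condition excludes. Thus $H_{bbb}$ controls $\|\vartheta\|_b^2$. Adding $H_{ppb}$ controls $\|\vartheta\|_p^2$ by~\eqref{eq:Gap}, and adding $H_{ppm}$ controls $\|\vartheta\|_m^2$.
\end{proof}

\subsection{Test Functionals}
For a triple $v=(v_p,v_b,v_m)$ with $\hat v_\alpha=f\chi_\alpha$, put $\Pi=\frac12\sum_i|f_i|^2-f_1f_2f_3$ and
\[
\J_0(v)=\sum_{t\in\mathcal T}A_t\,\E_t\Pi,\qquad\J_k(v)=\E_{ppp}\big((R^2-\tfrac13)^k\,\Pi\big),\quad k=1,3 .
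\]
Each of $\J_0$, $\pm\J_1$, $\pm\J_3$ has the form
\begin{equation}\label{eq:Test}
\J(v)=\sum_\alpha Q_{\Lambda_\alpha/\chi_\alpha}(v_\alpha)+\sum_{t=\alpha_1\alpha_2\alpha_3}C_{\lambda_t}(v_{\alpha_1},v_{\alpha_2},v_{\alpha_3}),
\end{equation}
where $\lambda_t$ is zero or a bump supported in $J_t$. The function $\Lambda_\alpha$ is obtained by integrating out two of the $\xi_i$, and we cut it off outside a small neighbourhood of $I_\alpha$. By construction, the first variation of the cubic part at $\beta=(\beta^p,\beta^b,\beta^m)$ has profile $-2\Lambda_\alpha$ near $I_\alpha$. So $\beta$ is a critical point of $\J$. For $\J_0$ we have $\Lambda_\alpha\gtrsim1$ on $I_\alpha$, and for $\J_k$ we have $\Lambda_p=O(w^k)$ on $I_p$.

In view of~\eqref{eq:Radial}, let $\ell_1(\J)$ be the value of~\eqref{eq:Test} at $\beta$ with every $F$ replaced by $F'$. Let $\ell_2(\J)$ be its value at $\beta$ in dimension $d+2$. Both change sign when $\J_k$ is replaced by $-\J_k$, by Lemma~\ref{L:Triangle}(1).

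\begin{lem}\label{L:Moments}
As $w\to0$,
\begin{align*}
\ell_1(\J_0)&=O(1),&\ell_1(\J_1)&=\tfrac13+O(w),&\ell_1(\J_3)&=O(w^2),\\
\ell_2(\J_0)&=O(w^{-2}),&\ell_2(\J_1)&=O(w^{-1}),&|\ell_2(\J_3)|&\gtrsim1 .
\end{align*}
\end{lem}
\begin{proof}
After an integration by parts, a quadratic term contributes
\[
\int\mathcal A(\Lambda_\alpha/\chi_\alpha)\,\chi_\alpha^2\,d\xi=\int\big(8\Lambda_\alpha'+O(|\Lambda_\alpha|)\big)\chi_\alpha\,d\xi
\]
to $\ell_1$. To $\ell_2$ it contributes a constant times
\[
\int\Lambda_\alpha(\chi_\alpha')^2\chi_\alpha^{-1}y^{d/2}\,dy=O\big(w^{-2}\sup\nolimits_{I_\alpha}|\Lambda_\alpha|\big).
\]
The cubic terms of $\J_0$ have bounded kernels and at most two factors $\chi_p$, and $\int|\chi_p'|=O(1/w)$. This proves the bounds for $\J_0$.

Let $G(E)=(E-\frac13)^k$. At $y_1=y_2=y_3=1$ we have $R^2=\frac13$ and, by homogeneity, $\partial R^2/\partial y_i=\frac19$. Thus $\Lambda_p'=\frac32\cdot\frac19+O(w)$ for $k=1$, and $\Lambda_p'=O(w^2)$ for $k=3$. The cubic term contributes $-\E_{ppp}G'(R^2)$ to $\ell_1$. This gives $\ell_1(\J_1)=\frac43-1+O(w)$ and $\ell_1(\J_3)=O(w^2)$. Up to a factor bounded above and below, the contribution of the cubic term to $\ell_2$ is
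\[
\iiint G(R^2)S^{d-2}\prod_i\chi_p'(y_i)\,dy=-\iiint\partial_1\partial_2\partial_3\big(G(R^2)S^{d-2}\big)\prod_i\chi_p(y_i)\,dy .
\]
This is $O(1)$ for $k=1$. For $k=3$ the derivative equals $6\cdot9^{-3}S^{d-2}+O(w)$, while the quadratic term contributes only $O(w)$.
\end{proof}

\section{Recovering the Potential and its Hessian}\label{S:Jets}
In this section we place copies of $\beta$ at several points of $M$ and prove Theorem~\ref{T:Jets}.

\subsection{Separating the Bands}
Let $n=d^2+d+1$, and let $x_1,\dots,x_n\in M$ depend on $h$ in any way. The number $w$ is small and fixed, depending only on $d$. \emph{Level} $j$ consists of the functions $\beta^p_{x_j},\beta^b_{x_j},\beta^m_{x_j}$, formed with $100^{-j}h$ in place of $h$. Their bands are $10^{4j}I_\alpha$, and we label them $p_j,b_j,m_j$. This change of parameter only rescales $F$ and multiplies the trace forms by positive constants. We may therefore describe each level in its own units.

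Number these functions $u_1,\dots,u_{3n}$ and their bands $I_1,\dots,I_{3n}$ by increasing frequency. Apply Proposition~\ref{P:Transfer}, with $K\geq10^{3n+2}$, to
\[
u=\sum_{k=1}^{3n}h^{10^k}u_k,\qquad\text{and put}\qquad u_k'=h^{-10^k}1_{I_k}(L)u'.
\]

\begin{lem}\label{L:Separate}
We have $\|u'_k\|\lesssim1$. If $\lambda$ is supported near $I_k$ and all its $C^j$ norms are $O(h^{-11})$, then $Q^U_\lambda(u_k')=Q^V_\lambda(u_k)+O(h^5)$. Moreover,
\[
C^U_\lambda(u'_{k_1},u'_{k_2},u'_{k_3})\leq C^V_\lambda(u_{k_1},u_{k_2},u_{k_3})+O(h^5)
\]
in the following two cases, stated in the units of level $j$.
\begin{enumerate}
\item The triple has type $t$ within level $j$, and $\lambda$ is a bump supported in $J_t$.
\item The triple is $(p_i,p_j,p_j)$ with $i<j$, and $\lambda$ is a bump supported in $(1+q/8,1+q)$, where $q=10^{4(i-j)}$.
\end{enumerate}
\end{lem}
\begin{proof}
Add the band $I_0=[0,1]$, on which $u'$ has norm $O(h^{-1})$. Outside the bands, $u'$ is $O(h^{K/4})$ and can be ignored. The first two claims follow from Proposition~\ref{P:Transfer}(1) and Lemma~\ref{L:Weight}.

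Expand both sides of Proposition~\ref{P:Transfer}(3) over unordered triples of bands. Order the triples by their largest index, then by the second largest, then by the smallest. A later triple carries at least five more powers of $h$ than an earlier one. By Corollary~\ref{C:Support}, it remains to check that earlier triples only form triangles of size less than $\min\supp\lambda$.

In the units of level $j$, all lower bands lie in $[0,4\cdot10^{-4}]$. A side from these bands and a side of length at most $1+O(w)$ cannot close up with a side from $I_b$ or $I_m$. By monotonicity of the size, the triples preceding $ppp$, $ppb$, $bbb$ and $ppm$ therefore have sizes at most $1.01$, $1.34$, $1.77$ and $1.95$ respectively. Those preceding $(p_i,p_j,p_j)$ have size at most $1+10^{-3}q+O(w)$.
\end{proof}

\subsection{Values and Distances}
\begin{prop}\label{P:Value}
There are points $x_j'\in M'$ such that the three functions $u_k'$ of level $j$ differ from the corresponding $\beta^\alpha_{x_j'}$ by $O(h^2)$ in norm, and
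\[
U(x_j')=V(x_j)+O(h^2).
\]
The constants do not depend on $x_1,\dots,x_n$.
\end{prop}
\begin{proof}
Fix a level, use its units, and drop $j$ from the notation. Let $x'$ minimise $\|u_b'-\beta^b_{x'}\|$. It suffices to prove the bounds along a subsequence of any sequence $h\to0$ with any choice of points. Uniformity then follows.

\emph{Step 1: convergence.} We take a profile decomposition of $(u'_p,u'_b,u'_m)$, as in~\cite{Ger}. That is, we successively choose sequences of points, at mutual distances $\gg h$, at which $\sum_\alpha|u'_\alpha|$ is asymptotically at least half as large as possible. Let $v^1,v^2,\dots$ be the limits at these points. By Lemma~\ref{L:Separate},
\[
\sum_i\int\psi(|\xi|^2)^2|\hat v^i_\alpha|^2\leq\lim\|\psi(L)u'_\alpha\|^2=\int\psi(|\xi|^2)^2\chi_\alpha^2
\]
for smooth $\psi$. In particular $\|v^i\|_\infty\to0$ by Bernstein's inequality. So the $u'_\alpha$ are uniformly small away from finitely many of the points. By Lemmas~\ref{L:Bound} and~\ref{L:Symbol}, each cubic form converges to the sum of the Euclidean forms of the $v^i$.

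Lemma~\ref{L:Separate} now shows that the functions $f^i=\hat v^i/\chi$ satisfy the hypotheses of Corollary~\ref{C:Rigid}(1). There is thus a single non-zero limit, a translate of $\beta$, and it carries all of the norm. It follows that
\[
e_\alpha:=u'_\alpha-1_{I_\alpha}(L)\beta^\alpha_{x'}\to0\quad\text{in norm}.
\]

\emph{Step 2: normalising the error.} Put $\tilde e_\alpha=(\chi_\alpha+h^{10})^{-1/2}(L)e_\alpha$ and
\begin{gather*}
a_1=\Big(U-\frac{\Scal_{g'}}6\Big)(x')-\Big(V-\frac{\Scal_g}6\Big)(x),\qquad a_2=\frac\pi3\big(\Scal_g(x)-\Scal_{g'}(x')\big),\\
\rho^2=\sum_\alpha\|\tilde e_\alpha\|^2+h^2(|a_1|+|a_2|).
\end{gather*}
We must show that $\rho=O(h^2)$, so suppose that $\rho/h^2\to\infty$. We may assume that $\sum\|\tilde e_\alpha\|^2/\rho^2\to\mathcal E$ and $h^2a_i/\rho^2\to\bar a_i$, with $\mathcal E+|\bar a_1|+|\bar a_2|=1$. We may also assume that $\tilde e_\alpha/\rho$ has a limit at $x'$. Write the Fourier transform of this limit on $\{\chi_\alpha>0\}$ as $\chi_\alpha^{1/2}\phi$. Then $\|\phi\|_\chi^2\leq\mathcal E$, and the limit of $e_\alpha/\rho$ has Fourier transform $\chi_\alpha\phi$.

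For fixed $\lambda$, the quadratic identity of Lemma~\ref{L:Separate} gives
\[
\langle\lambda(L)\beta^\alpha_{x'},e_\alpha\rangle=O(h^2+\|e_\alpha\|^2)=o(\rho).
\]
So $\phi$ has zero spherical means. The first-order condition for the minimiser $x'$ gives $\int\xi\,\phi\,\chi_b^2=0$.

\emph{Step 3: the test functionals.} Let $\J$ be one of $\J_0,\pm\J_1,\pm\J_3$. Define $\J^U$ and $\J^V$ on the two manifolds by~\eqref{eq:Test}, with $\chi_\alpha+h^{10}$ in the denominators. Lemma~\ref{L:Separate} gives
\[
\J^U(\beta_{x'}+e)\leq\J^V(\beta_x)+O(h^5).
\]
Expand the left side in $e$. By Lemma~\ref{L:Radial}, the terms without $e$ on the two sides differ by $h^2(a_1\ell_1+a_2\ell_2)+O(h^4)$. By the same lemma the linear term is $O(h^2\rho)$, since $\beta$ is a critical point. The cubic term is $O(\|e\|^3)=o(\rho^2)$. Dividing by $\rho^2$, we obtain
\begin{equation}\label{eq:Limit}
\mathcal Q(\J)+\bar a_1\ell_1(\J)+\bar a_2\ell_2(\J)\leq0,
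\end{equation}
where $\mathcal Q(\J)$ is the limit of the quadratic term. By Lemmas~\ref{L:Weight} and~\ref{L:Bound}, it is the sum of $\lim\sum_\alpha\langle\Lambda_\alpha(L)\tilde e_\alpha,\tilde e_\alpha\rangle/\rho^2$ and the terms of the Euclidean cubic part that are quadratic in $\phi$.

For the rest of the proof, constants are independent of $w$. Weak lower semicontinuity and Corollary~\ref{C:Rigid}(2) give
\[
\mathcal Q(\J_0)\geq\sum_{t\in\mathcal T}A_tH_t(\phi)+\Big(\min_\alpha\min_{I_\alpha}\Lambda_\alpha\Big)\big(\mathcal E-\|\phi\|_\chi^2\big)\gtrsim\mathcal E .
\]
We also have $|\mathcal Q(\pm\J_k)|\lesssim w^k\mathcal E$. Put $\bar a=|\bar a_1|+w^{-2}|\bar a_2|$. Then~\eqref{eq:Limit} and Lemma~\ref{L:Moments} give, in turn,
\[
\mathcal E\lesssim\bar a,\qquad|\bar a_1|\lesssim w\mathcal E+w^{-1}|\bar a_2|\lesssim w\bar a,\qquad w^{-2}|\bar a_2|\lesssim w\mathcal E+|\bar a_1|\lesssim w\bar a .
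\]
For small $w$ this forces $\bar a=\mathcal E=0$, a contradiction.
\end{proof}

\begin{prop}\label{P:Distance}
If $\dist(x_i,x_j)/h\to s\in(0,\infty)$, then $\dist(x_i',x_j')=\dist(x_i,x_j)+O(h^3)$.
\end{prop}
\begin{proof}
Let $i<j$, and let $s_h$ and $s_h'$ be the two distances divided by $h$. The triangles in case (2) of Lemma~\ref{L:Separate} are acute. Their sizes are $4/(4-q)+O(w)$, which lies inside the window. By Lemma~\ref{L:Triangle} we may use the kernels $\pm G(R^2)/S$ for any smooth $G$. For centres at distance $s$, the Euclidean form is a constant multiple of
\[
\Phi_G(s)=\iiint G(R^2)S^{d-4}\,\mathsf j(s\sqrt{y_1})\,\chi_{p_i}(y_1)\chi_{p_j}(y_2)\chi_{p_j}(y_3)\,dy ,
\]
where $\mathsf j(r)$ is the mean of $e^{ir\omega_1}$ over the unit sphere. If $s_h'$ is bounded, Proposition~\ref{P:Value} and Lemma~\ref{L:Radial} give
\begin{equation}\label{eq:Phi}
\Phi_G(s_h')=\Phi_G(s_h)+O(h^2).
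\end{equation}
If $s_h'\to\infty$, then Lemma~\ref{L:Bound} gives $\Phi_G(s)=0$ instead.

Replace $\mathsf j(s\sqrt{y_1})$ by any non-zero real-analytic function of $y_1$. The integral is then non-zero for some $G$. Indeed, the function has constant sign just below $\max\supp\chi_{p_i}$. Since $R$ increases strictly in each side, we can confine the integral to that region by supporting $G\geq0$ near the largest value of $R^2$.

Applied to $\mathsf j(s\sqrt{y_1})$, this excludes $s_h'\to\infty$. Applied to $\mathsf j(s'\sqrt{y_1})-\mathsf j(s\sqrt{y_1})$, it shows that every limit point $s'$ of $s_h'$ equals $s$. Applied to $\partial_s\mathsf j(s\sqrt{y_1})$, it gives a $G$ with $\Phi_G'(s)\neq0$. For this $G$, \eqref{eq:Phi} yields $s_h'=s_h+O(h^2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{T:Jets}}
\begin{proof}
Let $x\in M$, and let $(\mathbf e_k)$ be an orthonormal basis of $T_xM$. Let $z_1=0$, and let $z_2,\dots,z_n$ list the vectors $\pm\mathbf e_k$ and $\pm(\mathbf e_k+\mathbf e_l)$, $k<l$. Fix $N\geq1$ and take $x_j=\exp_x(hNz_j)$.

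Write $x_j'=\exp_{x_1'}(hNz_j')$. By Proposition~\ref{P:Distance}, the Gram matrices of the $z_j'$ and the $z_j$ agree up to $O_N(h^2)$. The $z_j$ contain a basis, so $z_j'=\iota z_j+O_N(h^2)$ for a linear isometry $\iota=\iota_h$. Since $U$ is bounded in $C^3$, Proposition~\ref{P:Value} gives
\[
\big|U(\exp_{x_1'}(hN\iota z_j))-V(\exp_x(hNz_j))\big|\leq Ch^2+O_N(h^3),
\]
with $C$ independent of $N$. Taking second differences, we find
\[
|U(x_1')-V(x)|+|\iota^*\nabla^2U(x_1')-\nabla^2V(x)|\leq CN^{-2}+O_N(h).
\]
Also $\|U-W\|_{C^2}\leq\eta+o(1)$. Let $h\to0$, then $N\to\infty$, then $\eta\to0$, and use the compactness of the frame bundle of $M'$.
\end{proof}

\section{From Local Invariants to an Isometry}\label{S:Main}
We now deduce Theorem~\ref{T:Main}. For a potential $V$, put
\[
P_V=\big(\Tr(\nabla^2V)^j\big)_{j=1}^d:M\to\R^d,\qquad\Psi_V=(\Delta^jV)_{j=0}^{2d}:M\to\R^{2d+1}.
\]
Let $\G$ consist of those $V\in\G_0$ such that $\Psi_V$ is an embedding and, on a dense subset of $M$, $dV\neq0$ and $dP_V$ is invertible. At any given point, the last two conditions are non-trivial polynomial conditions on the $3$-jet. They therefore hold on a countable dense set for generic $V$. The $1$-jet of $\Psi_V$ at a point is a surjective linear function of a finite jet of $V$. So the first condition is generic by multijet transversality, exactly as in Whitney's embedding theorem~\cite[Chapter~II]{GG}. Thus $\G$ is residual.

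\begin{prop}\label{P:Local}
Let $V\in\G$ be isospectral to $W$. Every non-empty open subset of $M$ contains a non-empty open set on which there is an isometric embedding $\varphi$ into $M'$ with $V=W\circ\varphi$.
\end{prop}
\begin{proof}
Shrink the open set so that $dV\neq0$ on it and $P_V$ maps it diffeomorphically onto a ball $\Omega$. By Sard's theorem we may assume that $\overline\Omega$ consists of regular values of $P_W$. Then $P_W$ has finitely many inverse branches $\psi_l$ over $\Omega$. Put
\[
\Gamma=V\circ P_V^{-1},\qquad\Gamma_l=W\circ\psi_l,\qquad\varphi_l=\psi_l\circ P_V .
\]
Shrinking again, we may assume for each $l$ that either $\Gamma_l=\Gamma$ on $\Omega$, in which case we call $l$ \emph{good}, or $|\Gamma_l-\Gamma|$ is bounded below. We will show that at each point $x$ of our open set, $d\varphi_l(x)$ is an isometry for some good $l$. This suffices, since one of finitely many closed sets covering an open set has non-empty interior.

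Take $\eta$ small and apply Proposition~\ref{P:Transfer} to $u=\beta_x$, where the profile of $\beta$ is now a bump with support $[1,1+\eta]$. Near $y=P_V(x)$, define $\Gamma^h$, $\psi^h_l$ and $\Gamma_l^h$ from $V_h$ and $W_h$ as above. Since $V_h\in\G_0$, Theorem~\ref{T:Jets} shows that the closed sets $\{\Gamma^h=\Gamma^h_l\}$, with $l$ good, cover a fixed neighbourhood of $y$. The union of their interiors is dense there. So at every point of this neighbourhood, $\Gamma^h$ agrees to infinite order with some good $\Gamma_l^h$.

Fix an integer $k>K$ and put $y_h=P_{V_h}(x)$. By~\eqref{eq:Besov} and Bernstein's inequality, the $C^j$ norms of $V_h$ and $W_h$ are $O(1+h^{K-j})$. By the chain rule, those of $P_{V_h}$, $P_{W_h}$, $\Gamma^h$ and $\Gamma^h_l$ are $O(1+h^{K-2-j})$. Along a subsequence, the limits
\[
\Xi(z)=\lim h^{k+2-K}\nabla^k\Gamma^h(y_h+hz),\qquad\Xi_l(z)=\lim h^{k+2-K}\nabla^k\Gamma_l^h(y_h+hz)
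\]
exist locally uniformly. For every $z$ there is a good $l$ with $\Xi(z)=\Xi_l(z)$.

Differentiate $V_h=\Gamma^h\circ P_{V_h}$ exactly $k$ times. Only the terms containing $\nabla^k\Gamma^h$ or $\nabla^{k+2}V_h$ survive in the limit. With $T=dP_V(x)$, the pull-back of the tensor field $\Xi$ is therefore
\[
T^*\Xi=-\nabla^k\Tr(Y\nabla^2\beta),\qquad Y=\sum_{j=1}^dj\,\partial_j\Gamma(y)\,(\nabla^2V(x))^{j-1}.
\]
The powers of the Hessian in this sum are linearly independent because $T$ is invertible, and $d\Gamma(y)\neq0$. So $Y\neq0$, and the Fourier support of $T^*\Xi$ is the whole annulus $\{1\leq|\xi|^2\leq1+\eta\}$.

Let $T_l$ be the limit of $dP_{W_h}$ at $\psi_l^h(y_h)$. In the same way, $T_l^*\Xi_l$ is a constant linear expression in the limit of $h^{k+2-K}\nabla^{k+2}W_h$ at that point. By~\eqref{eq:Besov}, the part of $W_h$ with spectrum outside $[\eps,1/\eps]$ contributes an amount that tends to zero uniformly as $\eps\to0$. By Proposition~\ref{P:Transfer}(2), the limit of the remaining part has Fourier support in the annulus. Hence so has $T_l^*\Xi_l$.

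In particular $\Xi$ and the $\Xi_l$ are real-analytic, so $\Xi=\Xi_l$ everywhere for one good $l$. Comparing Fourier supports, the transpose of $T^{-1}T_l$ maps the annulus into the annulus. Thus $d\varphi_l(x)=T_l^{-1}T+O(\eta)$ is within $O(\eta)$ of an isometry. Let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Main}]
Let $V\in\G$ be isospectral to $W$. Let $Z\subseteq M'$ be the closure of the union of the images of all maps $\varphi$ as in Proposition~\ref{P:Local}. Each of them satisfies $\Psi_W\circ\varphi=\Psi_V$, so $\Psi_W(Z)=\Psi_V(M)$. Compose $\Psi_W$ with a tubular projection onto $\Psi_V(M)$ and then with $\Psi_V^{-1}$. This gives a smooth map $\psi$ from a neighbourhood of $Z$ to $M$ that inverts every $\varphi$. By continuity,
\[
\psi(Z)=M,\qquad\psi^*g=g'\ \text{on }Z,\qquad W=V\circ\psi\ \text{on }Z.
\]
The area formula gives $\vol Z\geq\vol M=\vol M'$. Since $Z$ is closed, $Z=M'$. So $\psi$ is a Riemannian covering between manifolds of equal volume, hence an isometry, and $V=W\circ\psi^{-1}$.
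\end{proof}

\begin{appendices}
\section{Symbol Computations}\label{A:Symbols}
This appendix proves Lemmas~\ref{L:Symbol} and~\ref{L:Radial}.

\begin{proof}[Proof of Lemma~\ref{L:Symbol}]
(1) By the Gaussian bound in the proof of Lemma~\ref{L:Bound}, we may work in one chart. For an amplitude $q_0$ supported there and $0\leq\Re\tau\leq1$, we have
\begin{equation}\label{eq:WKB}
e^{-\tau L_U}\big(q_0e^{ix\cdot\xi/h}\big)\sim e^{ix\cdot\xi/h-\tau|\xi|_x^2}\sum_{j\geq0}h^jq_j(\tau,x,\xi).
\end{equation}
Indeed, the heat equation expresses $\partial_\tau q_j$ in terms of $q_{j-1}$ and $q_{j-2}$, so each $q_j$ is a polynomial in $\tau$ and $\xi$. The operators $e^{-\tau L_U}$ are uniformly bounded on each semiclassical Sobolev space. By Duhamel's formula, truncating at order $J$ leaves an error $O(h^{(1-\theta)J})$ in these spaces, times a polynomial in $|\tau|$ and $|\xi|$.

The function $B(u_2,\dots,u_n)$ is obtained from the diagonal of the kernel of
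\[
e^{-s_1\tau L_U}u_2e^{-s_2\tau L_U}\cdots u_ne^{-s_n\tau L_U}.
\]
To compute this diagonal, apply the operator to a localised plane wave $e^{ix\cdot k/h}$ and integrate in $k$. For any $\eps>0$, the region $|\tau|>h^{-\eps}$ is negligible by the decay of $m_F$. So is the region $|k|>h^{-\eps}$, since some $s_i\geq1/n$ and the operator is therefore smoothing. In the remaining region, write the $u_i$ as superpositions of plane waves and use~\eqref{eq:WKB} repeatedly, with $\eps$ small in terms of $J$. We get polynomials in $(\tau,s,k,\xi)$ times the exponential of
\[
-\tau\sum_is_i|k-\zeta_i|^2=-\tau\Big|k-\sum_is_i\zeta_i\Big|^2-\tau v(s,\xi).
\]
The Gaussian integral in $k$ cancels the factor $(\tau/\pi)^{d/2}$. It leaves $e^{-\tau v}$ times a polynomial in $(\tau^{\pm1},s,\xi)$, which equals $1$ at leading order.

The construction is invariant under $(h,\xi,\tau)\mapsto(ch,c\xi,c^{-2}\tau)$. So a monomial $\tau^l\xi^\alpha$ at order $h^j$ satisfies $2l=j+|\alpha|$, and in particular $l\geq0$. Rescaling the coordinates shows that its coefficient has weight $j$. Finally $\int(-\tau)^{n+l}e^{-\tau v}dm_F=F^{(n+l)}(v)$. The same computation for $\Tr\check F(L_U)$ gives multiples of $F^{(l)}(0)=0$.

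(2) The polynomials above are universal, so we may identify them for fixed $U$, $\tau>0$ and $0<s<1$. Put $t=h^2\tau$ and $\varsigma=s(1-s)$. The heat kernel expansion shows that the relevant operator has kernel
\[
(4\pi t)^{d/2}p_{st}(x,y)\,p_{(1-s)t}(x,y)\sim(4\pi\varsigma t)^{-d/2}e^{-\dist(x,y)^2/(4\varsigma t)}\sum_{l\geq0}t^lc_l(s,x,y).
\]
Here $c_l$ is a polynomial in $s$ of degree at most $l$, invariant under $s\mapsto1-s$. It is thus a polynomial in $\varsigma$ of degree at most $l/2$. Applying this kernel to a plane wave and using Laplace's method produces only further powers of $\varsigma\tau$. Every monomial $\varsigma^b\tau^a$ therefore has $b\leq a$, and
\[
\int_0^1\varsigma^bF^{(2+a)}(\varsigma y)\,ds=\partial_y^b\mathcal A^{a-b}\lambda(y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:Radial}]
Use normal coordinates $hz$ at $x$, and expand the symbols in Taylor series in $hz$. Powers of $z$ act as derivatives on the Fourier transforms of the arguments. The coefficient of $h^j$ is then a universal polynomial of weight $j$ in the curvature, $U$ and their covariant derivatives at $x$. There is no such polynomial of weight one, which gives the estimate for $B$. A radial function centred at a point at distance $O(h)$ from $x$ is a Euclidean translate up to $O(h^2)$ in these coordinates. This gives the statement about different centres.

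For a common centre, the coefficients of $T^U_{n,F}$ are $O(d)$-invariant. Those of odd weight vanish. The terms of weight $j\geq4$ are $O(h^{j-\theta(j-4)})=O(h^4)$, by the definition of a background. The term of weight two is a linear combination of $U(x)$ and $\Scal(x)$, so it can be computed for constant $U$ on a round sphere.

Use polar coordinates on the sphere and conjugate by the square root of the volume density, which commutes with the arguments. From $\sin^{-2}r=r^{-2}+\frac13+O(r^2)$ we get
\[
L_U=\Delta_{\R^d}+h^2\Big(U-\frac{\Scal}6+\frac{\Scal}{3d(d-1)}\,\Delta_{S^{d-1}}\Big)+O(h^4)
\]
as an expansion of the coefficients. The correction commutes with $\Delta_{\R^d}$ and with radial functions. To first order, it therefore inserts $-\tau$ times itself in the trace.

Let $N_d(l)$ be the dimension of the space of spherical harmonics of degree $l$ on $S^{d-1}$. The radial operator in degree $l$ on $\R^d$ is unitarily equivalent, through multiplication by a power of the radius, to the one in degree $l-1$ on $\R^{d+2}$. Moreover,
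\[
l(l+d-2)N_d(l)=d(d-1)N_{d+2}(l-1).
\]
Inserting $\Delta_{S^{d-1}}$ thus gives $d(d-1)$ times the trace on $\R^{d+2}$. Since $-\tau\,dm_F=dm_{F'}$ and $\tau(\tau/\pi)^{d/2}=\pi(\tau/\pi)^{(d+2)/2}$, we obtain~\eqref{eq:Radial}.

Finally let $\lambda=\Lambda/\chi_{10}$, where $\chi_{10}=\chi+h^{10}$. All derivatives of $\lambda$ are $O(h^{-11})$, so the remainders are harmless if we expand far enough. The integrand in each coefficient of the form contains one derivative of $\lambda$ and two derivatives of $\chi$, of arbitrary orders. It is thus $O(\chi_{10}^{-1-\eps}\chi^{2-2\eps})=O(1)$, and replacing $\lambda$ by $\Lambda/\chi$ changes it by $O(h^5)$.

The leading term of $\chi_{10}^{1/2}(L)(B\beta_x-\gamma_x)$ has profile $-h^{10}\Lambda\chi_{10}^{-1/2}=O(h^5)$, and there is no term of order $h$. Each later coefficient has a compactly supported Fourier transform bounded by a multiple of $\chi_{10}^{1/2-\eps}(1+\chi_{10}^{-1-\eps}\chi^{1-\eps})=O(1)$. This proves the last estimate.
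\end{proof}
\end{appendices}

\begin{thebibliography}{BGVZ09}
\small
\bibitem[BS95]{BS} R. Ba\~nuelos and A. S\'a Barreto. On the heat trace of Schr\"odinger operators. \emph{Comm. Partial Differential Equations} 20 (1995), 2153--2164.
\bibitem[BGVZ09]{BGVZ} A. O. Barvinsky, Yu. V. Gusev, G. A. Vilkovisky and V. V. Zhytnikov. Covariant perturbation theory (IV). Third order in the curvature. arXiv:0911.1168.
\bibitem[Bro87]{Bro} R. Brooks. On manifolds of negative curvature with isospectral potentials. \emph{Topology} 26 (1987), 63--66.
\bibitem[Br\"u84]{Bru} J. Br\"uning. On the compactness of isospectral potentials. \emph{Comm. Partial Differential Equations} 9 (1984), 687--698.
\bibitem[CdV81]{CdV} Y. Colin de Verdi\`ere. Une formule de traces pour l'op\'erateur de Schr\"odinger dans $\R^3$. \emph{Ann. Sci. \'Ecole Norm. Sup.} 14 (1981), 27--39.
\bibitem[CS08]{CoS} T. Coulhon and A. Sikora. Gaussian heat kernel upper bounds via the Phragm\'en--Lindel\"of theorem. \emph{Proc. London Math. Soc.} 96 (2008), 507--544.
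\bibitem[CS98]{CS} C. B. Croke and V. A. Sharafutdinov. Spectral rigidity of a compact negatively curved manifold. \emph{Topology} 37 (1998), 1265--1273.
\bibitem[DS99]{DS} M. Dimassi and J. Sj\"ostrand. \emph{Spectral Asymptotics in the Semi-Classical Limit}. Cambridge University Press, 1999.
\bibitem[Don05]{Don} H. Donnelly. Compactness of isospectral potentials. \emph{Trans. Amer. Math. Soc.} 357 (2005), 1717--1730.
\bibitem[ERT84]{ERT} G. Eskin, J. Ralston and E. Trubowitz. On isospectral periodic potentials in $\R^n$, I and II. \emph{Comm. Pure Appl. Math.} 37 (1984), 647--676 and 715--753.
\bibitem[Fos15]{Fos} D. Foschi. Global maximizers for the sphere adjoint Fourier restriction inequality. \emph{J. Funct. Anal.} 268 (2015), 690--702.
\bibitem[G\'er98]{Ger} P. G\'erard. Description du d\'efaut de compacit\'e de l'injection de Sobolev. \emph{ESAIM Control Optim. Calc. Var.} 3 (1998), 213--233.
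\bibitem[GG73]{GG} M. Golubitsky and V. Guillemin. \emph{Stable Mappings and Their Singularities}. Springer, 1973.
\bibitem[GK91]{GKa} C. S. Gordon and T. Kappeler. On isospectral potentials on tori. \emph{Duke Math. J.} 63 (1991), 217--233.
\bibitem[GS03]{GS} C. S. Gordon and D. Schueth. Isospectral potentials and conformally equivalent isospectral metrics on spheres, balls and Lie groups. \emph{J. Geom. Anal.} 13 (2003), 300--328.
\bibitem[Gui81]{Gui} V. Guillemin. Band asymptotics in two dimensions. \emph{Adv. in Math.} 42 (1981), 248--282.
\bibitem[GK80]{GK} V. Guillemin and D. Kazhdan. Some inverse spectral results for negatively curved 2-manifolds. \emph{Topology} 19 (1980), 301--312.
\bibitem[HMN24]{HMN} E.-M. Hekkelman, E. McDonald and T. D. H. van Nuland. Multiple operator integrals, pseudodifferential calculus, and asymptotic expansions. arXiv:2404.16338.
\bibitem[MT76]{MT} H. P. McKean and E. Trubowitz. Hill's operator and hyperelliptic function theory in the presence of infinitely many branch points. \emph{Comm. Pure Appl. Math.} 29 (1976), 143--226.
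\bibitem[NM98]{NM} A. Neumayr and W. Metzner. Fermion loops, loop cancellation, and density correlations in two-dimensional Fermi systems. \emph{Phys. Rev. B} 58 (1998), 15449.
\bibitem[ST19]{ST} A. Skripka and A. Tomskova. \emph{Multilinear Operator Integrals}. Lecture Notes in Mathematics 2250. Springer, 2019.
\bibitem[Smi18]{Smi} H. F. Smith. On the trace of Schr\"odinger heat kernels and regularity of potentials. arXiv:1809.05614.
\bibitem[SZ16]{SZ} H. F. Smith and M. Zworski. Heat traces and existence of scattering resonances for bounded potentials. \emph{Ann. Inst. Fourier} 66 (2016), 455--475.
\bibitem[Wei26]{Wei} Q. Wei. Generic spectral determination of semiclassical Schr\"odinger operators with $\mathbb Z_2$-symmetry. arXiv:2608.11111.
\bibitem[Wol79]{Wol} S. Wolpert. The length spectra as moduli for compact Riemann surfaces. \emph{Ann. of Math.} 109 (1979), 323--351.
\bibitem[Zel04]{Zel} S. Zelditch. Survey of the inverse spectral problem. arXiv:math/0402356.
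\end{thebibliography}
\end{document}
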